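\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}

\title{Groups of type $F_\infty$ with prescribed center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the centers of groups of type $F_\infty$ are exactly the recursively presented abelian groups, and that every countable abelian group is the center of a group of type $FP_\infty$. Both facts follow from a center-preserving embedding theorem, which also shows that every countable group embeds in a group of type $FP_\infty$.
\end{abstract}

\maketitle

\section{Introduction}

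Higher finiteness properties of groups go back to the work of Wall \cite{Wall} on finiteness conditions for CW-complexes. A group $G$ is of \emph{type $F_n$} if it has a classifying space with finite $n$-skeleton. It is of \emph{type $FP_n$} if the trivial $\Z G$-module $\Z$ has a projective resolution which is finitely generated in degrees at most $n$. Types $F_\infty$ and $FP_\infty$ are defined by requiring these conditions for all $n$. Groups of type $FP_1$ are finitely generated, and a group is of type $F_\infty$ if and only if it is finitely presented and of type $FP_\infty$ \cite[Ch.~VIII]{Brown}.

What such conditions say about the center of a group is an old problem. Remeslennikov \cite{Rem} found a finitely presented group whose center is not finitely generated, and Abels \cite{Abels} found a solvable one. Abels and Brown \cite{AB} showed that for each $n$ there is a group of rational matrices of type $F_n$ with center $\Z[1/p]$. These groups are not of type $FP_\infty$. In fact, by a theorem of Bieri \cite{Bieri80}, a group of rational matrices of type $FP_\infty$ has finitely generated center. This leaves the question of whether the same holds without linearity and, if not, which centers occur.

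For finitely presented groups the possible centers were determined by Ould Houcine \cite{Ould}, who proved a version of Higman's embedding theorem \cite{Hig} that preserves the center. Osin and Ould Houcine \cite{OO} refined this embedding and used it to move a carefully chosen center from an infinitely presented group into a finitely presented one, with applications to asymptotic cones. Neither paper provides finiteness properties beyond finite presentability.

When the center is ignored, much more is known. Leary \cite{Leary} embedded every countable group in a group of type $FP_2$. Recently Bartholdi and Mikhailov \cite{BM} showed that, for each finite $n$, countable groups embed in groups of type $FP_n$ and recursively presented groups embed in groups of type $F_n$. A preprint of OpenAI \cite{OAI} constructs a group of type $F_\infty$ containing all finitely presented groups. These theorems do not keep central subgroups central. Moreover, universal finitely presented groups cease to exist once a central element is prescribed (Remark \ref{nouniv}).

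In this paper we control the center in all dimensions at once. We call a group \emph{recursively presented} if it has a presentation with finitely or countably many generators and a recursively enumerable set of relators. A subgroup of such a group is \emph{recursively enumerable} if it is generated by a recursively enumerable set of words.

\begin{thm}\label{main}
Let $G$ be a countable group and let $A\le Z(G)$.
\begin{enumerate}
\item[(a)] $G$ embeds in a group $\Gamma$ of type $FP_\infty$ with $Z(\Gamma)=A$.
\item[(b)] If $G$ is recursively presented and $A$ is recursively enumerable, then $\Gamma$ can be chosen of type $F_\infty$.
\end{enumerate}
\end{thm}

In a finitely presented group one can enumerate the words that commute with all generators, as well as the relations between them. So its center is recursively presented. Taking $G=A$ in the theorem, we get a complete solution of the problem above.

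\begin{cor}
An abelian group is isomorphic to the center of a group of type $F_\infty$ if and only if it is recursively presented. It is isomorphic to the center of a group of type $FP_\infty$ if and only if it is countable.
\end{cor}

We know of no earlier example of a group of type $FP_\infty$ whose center is not finitely generated. Every countable abelian group embeds in the recursively presented group $\bigoplus_{\N}(\Q\oplus\Q/\Z)$, so we also obtain the following.

\begin{cor}
There is a group of type $F_\infty$ whose center contains a copy of every countable abelian group.
\end{cor}

For $A=\{1\}$, part (b) of the theorem is known from \cite{OAI}. In the same case part (a) extends the homological embedding theorems of \cite{Leary,BM} to $n=\infty$.

\begin{cor}
Every countable group embeds in a group of type $FP_\infty$.
\end{cor}

Our plan follows \cite{OO}: the desired center is first placed in a finitely generated group and then carried along a chain of embeddings. From \cite{Ould,OO} we take the center-preserving Higman embedding and two devices from its proof. One makes an infinitely generated subgroup central at the cost of finitely many relations, by letting new generators commute with finitely generated subgroups containing it. The other is an HNN-extension which conjugates a direct factor to the graph of a homomorphism.

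The higher finiteness properties come from an ascending HNN-extension along an endomorphism which annihilates homology. We do not claim this strategy as new; compare \cite{BM,OAI}. The K\"unneth argument behind it is that of Mather \cite{Mather} and of Baumslag, Dyer and Heller \cite{BDH}. We also borrow from Freyd and Heller \cite{FH} the use of an endomorphism conjugate to its square to keep a presentation finite. What we add is an explicit endomorphism of the required kind which fixes $A$. It is defined on a permutation group, and its main property comes from comparing the actions of $\Sym(\Omega)$ on $\Omega^3$ and $\Omega^4$ (Lemma \ref{cross}).

Section 2 gives a criterion for an ascending HNN-extension to be of type $FP_\infty$. The endomorphism is constructed in Section 3. In Section 4 we pass to finitely generated and finitely presented groups and prove Theorem \ref{main}.

\section{Null endomorphisms and ascending HNN-extensions}

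Maps are composed from right to left, and $0\in\N$. For a homomorphism $\alpha\colon U\to W$ and $c\in W$, we set $\alpha^c(u)=c\alpha(u)c^{-1}$. If the images of two homomorphisms $\alpha,\beta\colon U\to W$ commute elementwise, then $u\mapsto\alpha(u)\beta(u)$ is a homomorphism, denoted by $\alpha*\beta$. An identity $\gamma=\alpha*\beta$ always includes the assertion that the two images commute.

Consider the abelian group with one generator $[\alpha]$ for each homomorphism $\alpha\colon U\to W$ and with the relations
\begin{equation}\label{add}
[\gamma]=[\alpha]+[\beta]\quad\text{whenever}\quad\gamma=\alpha*\beta .
\end{equation}
We say that $\alpha$ is \emph{null} if $[\alpha]=0$. Such an equality is always an integral linear combination of finitely many relations (\ref{add}). We stress that conjugate homomorphisms are not identified in this definition.

For an injective endomorphism $\varphi$ of $U$, let
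$$
U*_\varphi=\langle U,t\mid tut^{-1}=\varphi(u),\ u\in U\rangle .
$$
We will test this group by the following criterion.

\begin{thm}[Bieri, Eckmann \cite{BE}; see also {\cite[Ch.~VIII, \S4]{Brown}}]\label{BE}
A finitely generated group $\Gamma$ is of type $FP_\infty$ if and only if $H_n(\Gamma;\prod_I\Z\Gamma)=0$ for every $n\ge1$ and every set $I$.
\end{thm}

Let $U$ be finitely generated. In this section $S,S_1,S_2,T$ denote finite symmetric generating sets of $U$ containing $1$. Let $X_S$ be the simplicial set whose $n$-simplices are the tuples $(u_0,\dots,u_n)\in U^{n+1}$ with $u_i^{-1}u_j\in S$ for all $i,j$. It is connected, and $U$ acts on it freely with finitely many orbits of simplices in each degree. The chain complex of the directed union of all $X_S$ is the standard free resolution of $\Z$ over $\Z U$.

An endomorphism $\alpha$ of $U$ maps $X_S$ to $X_T$ whenever $\alpha(S)\subseteq T$. We say that $\alpha$ \emph{kills degree $n$} if for every $S$ there is $T\supseteq\alpha(S)$ such that $\alpha_*\colon H_n(X_S)\to H_n(X_T)$ is zero. This property is preserved by composition with any endomorphism on either side.

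\begin{lem}\label{kill}
Let $\varphi$ be a null endomorphism of a finitely generated group $U$. For every $n\ge1$, some power of $\varphi$ kills degrees $1,\dots,n$.
\end{lem}

\begin{proof}
By induction we have a power $\psi$ of $\varphi$ which kills degrees $1,\dots,n-1$; for $n=1$ take the identity. It suffices to show that $\varphi\psi^2$ kills degree $n$. Given $S$, choose $S_1$ and $S_2$ so that both maps
$$
X_S\stackrel{\psi}{\longrightarrow}X_{S_1}\stackrel{\psi}{\longrightarrow}X_{S_2}
$$
vanish on $H_1,\dots,H_{n-1}$.

For a connected simplicial set $X$, let $D(X)$ be the kernel of the map $H_n(X\times X)\to H_n(X)\oplus H_n(X)$ given by the two projections. The K\"unneth formula yields a natural exact sequence
$$
0\to\bigoplus_{\substack{i+j=n\\ i,j\ge1}}H_i(X)\otimes H_j(X)\to D(X)\to
\bigoplus_{\substack{i+j=n-1\\ i,j\ge1}}\Tor(H_i(X),H_j(X))\to0 .
$$
Each of our two maps induces zero on the outer terms. Hence their composition induces the zero map $D(X_S)\to D(X_{S_2})$.

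Let $\Delta,\iota_1,\iota_2$ be the maps induced by $u\mapsto(u,u)$, $u\mapsto(u,1)$, $u\mapsto(1,u)$. For $z\in H_n(X_S)$, the class $\Delta_*z-\iota_{1*}z-\iota_{2*}z$ lies in $D(X_S)$. Therefore $z'=\psi^2_*z$ satisfies
\begin{equation}\label{prim}
\Delta_*z'=\iota_{1*}z'+\iota_{2*}z'\quad\text{in }H_n(X_{S_2}\times X_{S_2}).
\end{equation}
Suppose that $\gamma=\alpha*\beta$ for endomorphisms of $U$, and that $T\supseteq\alpha(S_2)\beta(S_2)$. The homomorphism $(u,v)\mapsto\alpha(u)\beta(v)$ maps $X_{S_2}\times X_{S_2}$ to $X_T$. Applying it to (\ref{prim}) gives $\gamma_*z'=\alpha_*z'+\beta_*z'$ in $H_n(X_T)$.

Now choose $T$ large enough for the finitely many relations (\ref{add}) which imply $[\varphi]=0$. This choice does not depend on $z$, and we obtain $\varphi_*z'=0$ in $H_n(X_T)$.
\end{proof}

\begin{lem}\label{criterion}
If $\varphi$ is an injective null endomorphism of a finitely generated group $U$, then $\Gamma=U*_\varphi$ is of type $FP_\infty$.
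\end{lem}

\begin{proof}
Regard $M=\prod_I\Z\Gamma$ as a right $\Gamma$-module. The chain complex of $X_S$ is finitely generated and free over $\Z U$ in each degree, and $\Z\Gamma$ is free over $\Z U$. Hence
\begin{equation}\label{lim}
H_n(U;M)=\varinjlim_S H_n\big(M\otimes_UC_*(X_S)\big)
=\varinjlim_S\prod_I\big(\Z\Gamma\otimes_UH_n(X_S)\big).
\end{equation}
The Mayer--Vietoris sequence of the HNN-extension \cite[Ch.~VII, \S9]{Brown} reads
$$
\cdots\to H_n(U;M)\stackrel{1-\Phi}{\longrightarrow}H_n(U;M)\to H_n(\Gamma;M)\to H_{n-1}(U;M)\stackrel{1-\Phi}{\longrightarrow}\cdots,
$$
where $\Phi$ is induced by $m\otimes c\mapsto mt^{-1}\otimes\varphi(c)$. On the right side of (\ref{lim}), the map $\Phi^k$ acts in each coordinate by $g\otimes z\mapsto gt^{-k}\otimes\varphi^k_*z$. By Lemma \ref{kill}, $\Phi$ is nilpotent on $H_n(U;M)$ for each $n\ge1$, so $1-\Phi$ is invertible there.

It follows that $H_n(\Gamma;M)=0$ for $n\ge2$, and that $H_1(\Gamma;M)$ is the kernel of $1-\Phi$ on $H_0(U;M)=\prod_IH_0(U;\Z\Gamma)$. This map acts coordinatewise. It is injective in each coordinate, by the same exact sequence with coefficients in $\Z\Gamma$ and the equality $H_1(\Gamma;\Z\Gamma)=0$. Thus $H_1(\Gamma;M)=0$, and Theorem \ref{BE} applies.
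\end{proof}

\section{Center-preserving null endomorphisms of permutation groups}

Let $\Omega$ and $Y$ be countably infinite sets. By $\Sym(\Omega)$ we mean the group of all permutations of $\Omega$. For $k\ge0$, let $\Omega^{(k)}$ be the set of $k$-tuples of distinct elements of $\Omega$; thus $\Omega^{(0)}$ is a point.

A homomorphism $\Sym(\Omega)\to\Sym(Y)$ is a \emph{tuple action} if each of its orbits is isomorphic to some $\Omega^{(k)}$. Equivalently, the stabilizer of each point of $Y$ is the pointwise stabilizer of a finite subset of $\Omega$. A tuple action is \emph{universal} if every $\Omega^{(k)}$, $k\ge 0$, occurs infinitely often among its orbits.

\begin{lem}\label{tuple}
Let $\Theta\colon\Sym(\Omega)\to\Sym(Y)$ be a universal action.
\begin{enumerate}
\item[(a)] Every universal action on $Y$ equals $\Theta^c$ for some $c\in\Sym(Y)$.
\item[(b)] If $\tau\colon\Sym(\Omega)\to\Sym(\Omega)$ is a tuple action with an orbit isomorphic to $\Omega$, then $\Theta\tau$ is universal.
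\item[(c)] If a tuple action $\tau$ on $Y$ has infinitely many fixed points, then $\Theta''=\tau*\Theta'$ for some universal actions $\Theta',\Theta''$ on $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows by matching the orbits. In (b), the stabilizer of a point under $\Theta\tau$ is a finite intersection of stabilizers of points under $\tau$, so $\Theta\tau$ is a tuple action. It contains infinitely many copies of the action induced by $\tau$ on $k$-tuples of distinct points. Tuples with entries in the given orbit form a copy of $\Omega^{(k)}$. For (c), take a universal action on the fixed set of $\tau$ and extend it trivially to an action $\Theta'$ on $Y$.
\end{proof}

The next lemma is the key step of the paper.

\begin{lem}\label{cross}
Let $\lambda\colon\Sym(\Omega)\to\Sym(Y)$ be an action with infinitely many orbits, all isomorphic to $\Omega$. Then $\lambda$ is null. More precisely, $\lambda=\lambda_1*\lambda_2$, and the equalities $[\lambda_1]=[\lambda_2]=0$ follow from finitely many relations \emph{(\ref{add})} between tuple actions with infinitely many fixed points.
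\end{lem}

\begin{proof}
Given a set $J$ and an injection $f\colon\Omega\times J\to Y$, define an action $\tau_f$ by
$$
\tau_f(u)\big(f(\omega,j)\big)=f(u\omega,j),
$$
all points outside the image of $f$ being fixed. We abbreviate $[\tau_f]$ to $[f]$.

Let $d,d'\colon\Omega\times\N\to Y$ be injections with disjoint images whose union has infinite complement. We claim that
\begin{equation}\label{dd}
[d]=[d'].
\end{equation}
Choose injections $e_1,\dots,e_4\colon\Omega^{(2)}\times\N\to Y$ so that the images of $d,d',e_1,\dots,e_4$ are pairwise disjoint and the complement $Y_0$ of their union is infinite. Define injections $f_i,f_i'\colon\Omega\times(\Omega\times\N)\to Y$ by
\begin{gather*}
f_i(\omega,\eta,n)=f'_i(\omega,\eta,n)=e_i(\omega,\eta,n)\quad\text{if }\omega\ne\eta,\\
f_i(\eta,\eta,n)=d(\eta,n),\qquad f'_i(\eta,\eta,n)=d'(\eta,n).
\end{gather*}

Fix $I\subseteq\{1,2,3,4\}$ with $|I|\ge3$. Let $D\subseteq\Omega^I$ be the diagonal. For $i\in I$, let $L_i\subseteq\Omega^I$ consist of the tuples in which all coordinates other than the $i$th are equal. Since $|I|\ge3$, we have $L_i\cap L_j=D$ for $i\ne j$. We can therefore define an injection $h\colon\Omega^I\times\N\to Y$ as follows. If $x\in L_i$ has $i$th coordinate $\omega$ and all other coordinates $\eta$, set $h(x,n)=f_i(\omega,\eta,n)$. Map the remaining points injectively to a subset of $Y_0$ with infinite complement in $Y_0$.

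Using $h$, we transfer the following actions of $\Sym(\Omega)$ to $Y$. All of them are trivial on the factor $\N$, and each is extended trivially outside the image of the indicated invariant set:
\begin{itemize}
\item $\pi_i$ is the action on the $i$th coordinate of $\Omega^I\times\N$;
\item $\rho_i$ is the action on the $i$th coordinate of $(\Omega^I\setminus L_i)\times\N$;
\item $\rho$ is the diagonal action on $(\Omega^I\setminus D)\times\N$.
\end{itemize}
We have $\pi_i=\tau_{f_i}*\rho_i$. The actions $\pi_i$, $i\in I$, commute pairwise. Their product is the diagonal action on $\Omega^I\times\N$, which equals $\tau_d*\rho$. Consequently,
\begin{equation}\label{one}
[d]+[\rho]=\sum_{i\in I}\big([f_i]+[\rho_i]\big).
\end{equation}

Now change $h$ on $D\times\N$ by using $d'$ in place of $d$. The result is again an injection. The change replaces $f_i$ by $f'_i$, and it does not affect $\rho$ or $\rho_i$. Subtracting the resulting version of (\ref{one}) from the original one, we get
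\begin{equation}\label{two}
[d]-[d']=\sum_{i\in I}\big([f_i]-[f'_i]\big).
\end{equation}
The maps $d,d',f_i,f'_i$ were chosen independently of $I$. Comparing (\ref{two}) for $\{1,2,3,4\}$ and for $\{1,2,3,4\}\setminus\{i\}$, we find that $[f_i]=[f'_i]$ for every $i$. Thus (\ref{two}) gives (\ref{dd}).

Next let $d\colon\Omega\times\N\to Y$ be any injection whose image has infinite complement. Splitting $\N$ into two infinite sets, we write $\tau_d=\tau_{d_1}*\tau_{d_2}$ with injections $d_1,d_2\colon\Omega\times\N\to Y$. Applying (\ref{dd}) to $d$, $d_1$ and $d_2$ with a common $d'$, we get $[d]=[d_1]=[d_2]$. Hence $[d]=2[d]$, that is, $[d]=0$.

Finally, dividing the orbits of $\lambda$ into two infinite families gives $\lambda=\lambda_1*\lambda_2$, where both factors have the form $\tau_d$ just considered. Every action used above other than $\lambda$, including the partial products of the $\pi_i$, is a tuple action with infinitely many fixed points.
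\end{proof}

We now build a null endomorphism which fixes a given central subgroup. The statement records the finite amount of information about it that will be needed in Section 4.

\begin{thm}\label{system}
Let $H$ be a countable group, $A\le Z(H)$, and let $G_1,G_2\le H$ be elementwise commuting subgroups with $G_1\cap G_2=A$. Then there are a group $W\ge H$ with $A\le Z(W)$, endomorphisms
$$
\theta=\tau_0,\ \tau_1,\ \dots,\ \tau_m=\varphi
$$
of $W$, a finite set $C\subseteq W$, and a finite list $\mathcal L$ of valid identities with the following properties.
\begin{enumerate}
\item[(a)] The maps $\theta$ and $\varphi$ are injective, and $\varphi$ fixes $G_1$ pointwise. Both $C$ and $\theta(W)$ centralize $G_2$.
\item[(b)] The list $\mathcal L$ contains two identities $\theta\theta=\theta^{c_1}$ and $\theta\varphi=\theta^{c_2}$ with $c_1,c_2\in C$. Its remaining members have the form $\tau_i=\tau_j*\tau_k$ or $\tau_i=\tau_j^c$ with $c\in C$.
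\item[(c)] Every index $i>0$ occurs exactly once in one of these remaining identities whose other indices are smaller than $i$.
\item[(d)] In any abelian group, the equations $x_i=x_j+x_k$ corresponding to the identities $\tau_i=\tau_j*\tau_k$ of $\mathcal L$ imply $x_m=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $H$ act on $\Omega=H\times\N$ by left multiplication, and let $W$ be the centralizer of $A$ in $\Sym(\Omega)$. Then $H\le W$ and $A\le Z(W)$. Let $H$ act diagonally on $\Omega^2$, and let $W'$ be the centralizer of $A$ in $\Sym(\Omega^2)$.

Let $E$ be the quotient of $\Omega^2\times G_2$ by the identifications $(ap,g)\sim(p,ag)$, $a\in A$. The group $W'$ acts on $E$ through the first factor, and $G_2$ acts by left multiplication on the second. These actions commute and agree on $A$. Since $G_1$ acts on $\Omega^2$ by elements of $W'$, we obtain an action of $G_1G_2$ on $E$. Each $G_1$-orbit in $\Omega^2$ is free and gives one free $G_1G_2$-orbit in $E$. So $E$ and $\Omega$ are both free $G_1G_2$-sets with countably infinitely many orbits.

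Identify $E$ with $\Omega$ by a $G_1G_2$-equivariant bijection. The action of $W'$ becomes a homomorphism
$$
\kappa\colon W'\to W
$$
whose image centralizes $G_2$. If $T$ is a transversal of $A$ in $G_2$, then $E=\Omega^2\times T$ with $W'$ acting on the first factor. In particular, $\kappa$ is injective. For $u\in W$ set
$$
\alpha(u)=\kappa(u\times1),\qquad\beta(u)=\kappa(1\times u),\qquad\varphi(u)=\kappa(u\times u).
$$
Then $\varphi$ is injective, and it fixes $G_1$ pointwise by the equivariance of our identification. If $\sigma$ is the image under $\kappa$ of the map interchanging the coordinates of $\Omega^2$, then
\begin{equation}\label{ab}
\beta=\alpha^\sigma,\qquad\varphi=\alpha*\beta .
\end{equation}

Let $\Omega_0$ be a set of representatives of the $A$-orbits in $\Omega$. It is infinite, and $Y=\Omega\times\Omega_0$ is a set of representatives of the $A$-orbits in $\Omega^2$. As $A$ acts freely, every permutation of $Y$ extends uniquely to an element of $W'$. Composing with $\kappa$, we get an injective homomorphism
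$$
\varepsilon\colon\Sym(Y)\to W
$$
whose image centralizes $G_2$. Under $\varepsilon$, the set $\Omega$ is a disjoint union of copies of the $\Sym(Y)$-set $Y$.

Let $\lambda$ be the action of $\Sym(\Omega)$ on the first coordinate of $Y$. For $u\in W$, the permutation $u\times1\in W'$ preserves $Y$ and restricts to $\lambda(u)$. Thus $\alpha=\varepsilon\lambda|_W$. Fix a universal action $\Theta$ on $Y$ and put
$$
\theta=\varepsilon\Theta|_W .
$$
This endomorphism is injective and its image centralizes $G_2$.

Observe that $\varepsilon\Theta$ is a tuple action of $\Sym(\Omega)$ on $\Omega$ with an orbit isomorphic to $\Omega$. Likewise, $\varphi$ is the restriction to $W$ of the tuple action $u\mapsto u\times u\times1$ on $\Omega^2\times T$, and the diagonal of $\Omega^2$ provides such an orbit. Parts (a) and (b) of Lemma \ref{tuple} now give
\begin{equation}\label{idem}
\theta\theta=\theta^{c_1},\qquad\theta\varphi=\theta^{c_2}
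\end{equation}
for some $c_1,c_2\in\varepsilon(\Sym(Y))$.

It remains to assemble the list. Start with the finitely many identities between actions on $Y$ given by Lemma \ref{cross}, including $\lambda=\lambda_1*\lambda_2$. For each non-universal action $\tau\ne\lambda$ occurring in them, add an identity $\Theta''=\tau*\Theta'$ from Lemma \ref{tuple}(c). For each universal action other than $\Theta$ which has now appeared, add an identity expressing it as $\Theta^c$. Order the actions by taking $\Theta$ first, then the other universal actions, then the remaining actions other than $\lambda$, and finally $\lambda$.

Restrict all these actions to $W$ and compose them with $\varepsilon$. We obtain a sequence of endomorphisms of $W$ which starts with $\theta$ and ends with $\alpha$, together with a list of identities between them. Append $\beta$ and $\varphi$ to the sequence, and append (\ref{ab}) and (\ref{idem}) to the list. Let $C$ be the set of conjugating elements in the list; it lies in $\kappa(W')$. Properties (a)--(c) hold by construction.

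For (d), Lemma \ref{cross} shows that the equations force the variable of $\alpha$ to vanish. To do the same for $\beta$, insert just before $\varphi$ the conjugate $\tau^\sigma$ of every term $\tau$ preceding $\alpha$. Add to $\mathcal L$ the identities defining these conjugates, and the $\sigma$-conjugates of the identities from Lemma \ref{cross}. This preserves (a)--(c). Now the variables of both $\alpha$ and $\beta$ vanish, and (d) follows from $\varphi=\alpha*\beta$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We refer to the hypothesis of Theorem \ref{main}(b) as the \emph{recursive case}. In this case we will need the center-preserving Higman embedding.

\begin{thm}[Ould Houcine \cite{Ould}; see also {\cite[Theorem 3.2]{OO}}]\label{OH}
Every finitely generated recursively presented group $K$ embeds in a finitely presented group $H$ with $Z(H)=Z(K)$.
\end{thm}

We first reduce to finitely generated groups, by the argument of Higman, Neumann and Neumann \cite{HNN} performed over $A$.

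\begin{lem}\label{fg}
Let $G$ be countable and $A\le Z(G)$. Then $G$ embeds in a finitely generated group $G^+$ with $A\le Z(G^+)$. In the recursive case, $G^+$ is recursively presented and $A$ is recursively enumerable in $G^+$.
\end{lem}

\begin{proof}
Let $g_0,g_1,\dots$ list the generators of $G$, with repetitions if necessary, and let $F(x,y)$ be a free group. In $G\times F(x,y)$ consider the families $(y^{-i}xy^i)_{i\in\N}$ and $(g_ix^{-i}yx^i)_{i\in\N}$. Projecting to $F(x,y)$, we see that each freely generates a subgroup which meets $A$ trivially. So we can form the HNN-extension $G^+$ whose stable letter $r$ commutes with $A$ and conjugates the first family to the second. Each $g_i$ is an explicit word in $x,y,r$. All the assertions follow.
\end{proof}

The next lemma proves the theorem except for the possibility that the center is too large.

\begin{lem}\label{central}
Let $G$ be finitely generated and $A\le Z(G)$. Then $G$ embeds in a group $\Gamma_0$ of type $FP_\infty$ with $A\le Z(\Gamma_0)$. In the recursive case, $\Gamma_0$ can be chosen of type $F_\infty$.
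\end{lem}

\begin{proof}
Let $K=(G\times G)/\{(a,a^{-1}):a\in A\}$, and let $G_1,G_2$ be the images of the two factors. They are commuting copies of $G$ which intersect in $A$. In the recursive case $K$ is recursively presented, and we take $H$ from Theorem \ref{OH}. Otherwise we take $H=K$. In either case $H$ is finitely generated and $A\le Z(H)$. Apply Theorem \ref{system}. Below, (a)--(d) refer to the parts of that theorem.

Let $\Sigma_1$ be a finite generating set of $H$ containing generating sets of $G_1$ and $G_2$. Put
$$
\Sigma_2=C\cup\theta(\Sigma_1\cup C),\qquad U_0=\langle\Sigma_1\cup\Sigma_2\rangle\le W .
$$
By (a), the set $\Sigma_2$ centralizes $G_2$. The identity $\theta\theta=\theta^{c_1}$ shows that $\theta(U_0)\le U_0$. By (c) and induction, $\tau_i(U_0)\le U_0$ for all $i$. Hence, by (d), $\varphi$ restricts to an injective null endomorphism of $U_0$. The group $U_0*_\varphi$ is of type $FP_\infty$ by Lemma \ref{criterion}. It contains $G_1\cong G$, and $A$ is central in it because $\varphi$ fixes $A$ pointwise. This proves the first assertion.

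In the recursive case we replace $U_0$ by a group which maps onto it. Let $F$ be the free group on the disjoint union $\Sigma$ of $\Sigma_1$ and $\Sigma_2$, and let $p\colon F\to U_0$ be the natural map. Choose endomorphisms $\tilde\tau_i$ of $F$ with $p\tilde\tau_i=\tau_ip$, and write $\tilde\theta=\tilde\tau_0$, $\tilde\varphi=\tilde\tau_m$. Let $R_0\subseteq\ker p$ be the finite set consisting of the following words:
\begin{enumerate}
\item[(i)] a finite set of defining relators of $H$ on $\Sigma_1$;
\item[(ii)] the commutators $[x,g]$, where $x\in\Sigma_2$ and $g\in\Sigma_1\cap G_2$;
\item[(iii)] the words $\tilde\varphi(g)g^{-1}$, where $g\in\Sigma_1\cap G_1$;
\item[(iv)] the words which express the identities of $\mathcal L$ on the generators.
\end{enumerate}
In (iv), an identity $\tau_i=\tau_j*\tau_k$ contributes the words $[\tilde\tau_j(x),\tilde\tau_k(y)]$ and $\tilde\tau_i(x)^{-1}\tilde\tau_j(x)\tilde\tau_k(x)$ for all $x,y\in\Sigma$. The identity $\theta\varphi=\theta^{c_2}$ contributes the words $\tilde\theta(\tilde\varphi(x))^{-1}c_2\tilde\theta(x)c_2^{-1}$, $x\in\Sigma$, and similarly for the other conjugacy identities.

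Let $R$ be the normal closure of $R_0\cup\tilde\theta(R_0)$ in $F$, and let $N=\tilde\theta^{-1}(R)$. By (iv), the lifted endomorphisms satisfy all identities of $\mathcal L$ modulo $R$ on the whole of $F$. We claim that
\begin{equation}\label{N}
R\le N\le\ker p,\qquad\tilde\tau_i(N)\le R\ \text{ for all }i,\qquad\tilde\varphi^{-1}(N)\le N .
\end{equation}

For $w\in R_0$ we have $\tilde\theta(w)\in R$, and $\tilde\theta\tilde\theta(w)$ is conjugate to $\tilde\theta(w)$ modulo $R$. So both $w$ and $\tilde\theta(w)$ lie in $N$, whence $R\le N$. Clearly $R\le\ker p$. If $w\in N$, then $\theta(p(w))=p(\tilde\theta(w))=1$, and $p(w)=1$ since $\theta$ is injective. The inclusion $\tilde\tau_i(N)\le R$ holds for $i=0$ by definition, and for all $i$ by (c) and induction. Finally, suppose that $\tilde\varphi(w)\in N$. Then $\tilde\theta\tilde\varphi(w)\in R$. This word is conjugate to $\tilde\theta(w)$ modulo $R$, so $w\in N$. This proves (\ref{N}).

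By (\ref{N}), the $\tilde\tau_i$ induce endomorphisms of $U=F/N$ which satisfy $\mathcal L$. The endomorphism $\bar\varphi$ induced by $\tilde\varphi$ is injective by (\ref{N}) and null by (d). Hence $\Gamma_0=U*_{\bar\varphi}$ is of type $FP_\infty$ by Lemma \ref{criterion}. Moreover,
$$
\Gamma_0=\big\langle\Sigma,t\ \big|\ R_0,\ \tilde\theta(R_0),\ txt^{-1}=\tilde\varphi(x)\ (x\in\Sigma)\big\rangle .
$$
Indeed, for $w\in N$ these relations give $twt^{-1}=\tilde\varphi(w)$, and $\tilde\varphi(w)\in R$. So they imply $w=1$. Thus $\Gamma_0$ is finitely presented, and therefore of type $F_\infty$.

By (i) there is a homomorphism $H\to U$. Its composition with the map $U\to U_0$ induced by $p$ is the inclusion of $H$, so $H$ embeds in $\Gamma_0$. The subgroup $A$ commutes with $\Sigma_1$ because it is central in $H$. It commutes with $\Sigma_2$ by (ii), since $A\le G_2$. It commutes with $t$ by (iii), since $A\le G_1$. Hence $A\le Z(\Gamma_0)$.
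\end{proof}

One more HNN-extension removes the unwanted part of the center.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{fg} and \ref{central}, $G$ embeds in a group $\Gamma_0$ of type $FP_\infty$ with $A\le Z(\Gamma_0)$. Apply Lemma \ref{central} again, this time to $\Gamma_0/A$ and its trivial subgroup. We get a group $V$ of type $FP_\infty$ and a homomorphism $q\colon\Gamma_0\to V$ with kernel $A$. In the recursive case we choose $\Gamma_0$ of type $F_\infty$. Then $\Gamma_0/A$ is recursively presented, so $V$ can be chosen of type $F_\infty$ as well. Replacing $V$ by $V\times\Z$, we may assume that $V\ne\{1\}$. Let
$$
\Gamma=\big\langle\Gamma_0\times V,\ s\ \big|\ s^{-1}(g,1)s=(g,q(g)),\ g\in\Gamma_0\big\rangle .
$$
This is an HNN-extension whose base and associated subgroups are of type $FP_\infty$, so it is of type $FP_\infty$ \cite[\S2]{BieriNotes}. In the recursive case it is also finitely presented, hence of type $F_\infty$. It contains $G$ as a subgroup of $\Gamma_0\times\{1\}$, and $A$ is central in it.

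Conversely, let $z\in Z(\Gamma)$. The action of $\Gamma$ on its Bass--Serre tree is transitive on vertices. The tree is not a line, because the associated subgroups are proper. If $z$ had an axis, this axis would be $\Gamma$-invariant, which is impossible. So $z$ fixes a vertex and, being central, fixes the whole tree. In particular it lies in the edge stabilizer $\Gamma_0\times\{1\}$, say $z=(g,1)$. Since $z$ commutes with $s$, we have $q(g)=1$, that is, $g\in A$. Thus $Z(\Gamma)=A$.
\end{proof}

\begin{rem}\label{nouniv}
In contrast with the case $A=\{1\}$, the group $\Gamma$ in Theorem \ref{main}(b) cannot be chosen independently of $G$ when $A=\Z/2\Z$. Suppose that $\Gamma$ is finitely presented with a central involution $z$, and that every finitely presented group with a central involution $h$ embeds in $\Gamma$ with $h\mapsto z$. Let $P$ be a torsion-free finitely presented group with unsolvable word problem \cite{CM}. For a word $w$ in its generators, let
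$$
P_w=\big\langle P\times\langle h\mid h^2\rangle,\ s\ \big|\ [s,h]=1,\ s^{-1}ws=wh\big\rangle .
$$
If $w=1$ in $P$, then $h=1$ in $P_w$. Otherwise $P_w$ is an HNN-extension and $h$ is a central involution. Searching for homomorphisms $P_w\to\Gamma$ with $h\mapsto z$ would therefore enumerate the nontrivial words of $P$, a contradiction.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Abels} H. Abels, \textit{An example of a finitely presented solvable group}, in: Homological Group Theory (Durham, 1977), London Math. Soc. Lecture Note Ser. \textbf{36} (1979), 205--211.

\bibitem{AB} H. Abels, K. S. Brown, \textit{Finiteness properties of solvable $S$-arithmetic groups: an example}, J. Pure Appl. Algebra \textbf{44} (1987), 77--83.

\bibitem{BM} L. Bartholdi, R. Mikhailov, \textit{Every countable group embeds in a group of type $FP_n$}, preprint (2026), arXiv:2609.37562.

\bibitem{BDH} G. Baumslag, E. Dyer, A. Heller, \textit{The topology of discrete groups}, J. Pure Appl. Algebra \textbf{16} (1980), 1--47.

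\bibitem{Bieri80} R. Bieri, \textit{A connection between the integral homology and the centre of a rational linear group}, Math. Z. \textbf{170} (1980), 263--266.

\bibitem{BieriNotes} R. Bieri, Homological dimension of discrete groups, 2nd ed., Queen Mary College Mathematics Notes, London, 1981.

\bibitem{BE} R. Bieri, B. Eckmann, \textit{Finiteness properties of duality groups}, Comment. Math. Helv. \textbf{49} (1974), 74--83.

\bibitem{Brown} K. S. Brown, Cohomology of groups, Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem{CM} D. J. Collins, C. F. Miller III, \textit{The word problem in groups of cohomological dimension 2}, in: Groups St Andrews 1997 in Bath, I, London Math. Soc. Lecture Note Ser. \textbf{260} (1999), 211--218.

\bibitem{FH} P. Freyd, A. Heller, \textit{Splitting homotopy idempotents II}, J. Pure Appl. Algebra \textbf{89} (1993), 93--106.

\bibitem{Hig} G. Higman, \textit{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A \textbf{262} (1961), 455--475.

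\bibitem{HNN} G. Higman, B. H. Neumann, H. Neumann, \textit{Embedding theorems for groups}, J. London Math. Soc. \textbf{24} (1949), 247--254.

\bibitem{Leary} I. J. Leary, \textit{Subgroups of almost finitely presented groups}, Math. Ann. \textbf{372} (2018), 1383--1391.

\bibitem{Mather} J. N. Mather, \textit{The vanishing of the homology of certain groups of homeomorphisms}, Topology \textbf{10} (1971), 297--298.

\bibitem{OAI} OpenAI, \textit{A universal group of type $F_\infty$}, preprint (September 2026), github.com/openai/math.

\bibitem{OO} D. Osin, A. Ould Houcine, \textit{Finitely presented groups with infinitely many non-homeomorphic asymptotic cones}, arXiv preprint (August 2011).

\bibitem{Ould} A. Ould Houcine, \textit{Embeddings in finitely presented groups which preserve the center}, J. Algebra \textbf{307} (2007), 1--23.

\bibitem{Rem} V. N. Remeslennikov, \textit{A finitely presented group whose center is not finitely generated}, Algebra i Logika \textbf{13} (1974), 450--459.

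\bibitem{Wall} C. T. C. Wall, \textit{Finiteness conditions for CW-complexes}, Ann. of Math. (2) \textbf{81} (1965), 56--69.

\end{thebibliography}
\end{document}
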